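\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\A{{\mathbb A}}\def\F{{\mathbb F}}\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\P{{\mathbb P}}
\def\O{{\mathcal O}}\def\fX{{\mathfrak X}}\def\cX{{\mathcal X}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}\def\cP{{\mathcal P}}\def\cB{{\mathcal B}}
\def\Kb{{\overline K}}\def\WM{\mathrm{WM}}\def\Nm{\mathrm{Nm}}
\def\ch{\mathrm{ch}}\def\pr{\mathrm{pr}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Weight-monodromy and its torsion analogue]{The weight-monodromy conjecture is equivalent to its torsion analogue}
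\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K.~Ito proposed a version of the weight-monodromy conjecture with $\F_\ell$-coefficients and verified it in five cases. We show that, over any $p$-adic field, his conjecture is equivalent to Deligne's conjecture for a single prime $\ell_0\ne p$. For threefolds the equivalence holds variety by variety. For semi-stable varieties, the primes that have to be excluded are then bounded in terms of the dimension and the degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\O_K$, inertia group $I_K$, and residue field of order $q$. Let $X$ be a proper smooth scheme over $K$. For a prime $\ell\neq p$, the action of $I_K$ gives the monodromy filtration on $H^w(X_\Kb,\Q_\ell)$. Deligne's \emph{weight-monodromy conjecture} predicts that its $i$-th graded piece is pure of weight $w+i$. We write $\WM_\ell(X)$ for this statement, taken for all $w$ and $i$.

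There is also a monodromy filtration on $H^w(X_\Kb,\F_\ell)$ for almost all $\ell$, that is, for all but finitely many $\ell\ne p$. K.~Ito made the following conjecture about it.

\begin{conj}[{\cite[Conjecture 1.1]{KI}}]\label{conj}
For each $i$ there is a monic $P_i\in\Z[T]$, with all roots of absolute value $q^{(w+i)/2}$, such that for almost all $\ell$ every lift of the geometric Frobenius is annihilated by $P_i$ on the $i$-th graded piece of $H^w(X_\Kb,\F_\ell)$.
\end{conj}

The main theorem of \cite{KI} establishes this in equal characteristic, for abelian varieties, for $w\le2$ or $w\ge 2\dim X-2$, for quotients of Drinfeld spaces, and for set-theoretic complete intersections in toric varieties. Ito and Zou \cite{IZ} have since treated hyper-K\"ahler varieties by reduction to $w=2$. Deligne's conjecture is known in all these cases, but each needs a further argument special to its geometry. As Ito points out, the $\ell$-adic statement gives no evident control, as $\ell$ varies, of the torsion in the cokernel of the monodromy operator.

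Our main theorem removes this gap between the two conjectures.

\begin{thm}\label{A}
Fix a prime $\ell_0\ne p$ and an integer $n\ge0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\WM_{\ell_0}(X)$ holds for every proper smooth $X$ over $K$ of dimension at most $n$.
\item[(b)] Conjecture \ref{conj} holds for every $(X,w)$ with $w\le n$ or $w\ge 2\dim X-n$.
\end{enumerate}
In particular, Conjecture \ref{conj} is equivalent to Deligne's conjecture for $\ell_0$.
\end{thm}

We deduce it from a statement about one variety. Let $\fX$ be a projective strictly semi-stable scheme over $\O_K$ of relative dimension $n$, with an ample line bundle $L$. A \emph{flag} is a chain $\fX=\fX_n\supset\dots\supset\fX_1$ in which $\fX_{m-1}$ is cut out in $\fX_m$ by a section of a power of $L$, transversally to all strata of the special fiber. Flags exist after an unramified extension of $K$. Each $\fX_m$ is strictly semi-stable, and we write $X_m$ for its generic fiber.

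\begin{thm}\label{B}
Let $X$ be proper smooth over $K$ of dimension $n$, and fix $\ell_0\neq p$. Suppose that we are in one of the following cases:
\begin{enumerate}
\item $n\le3$.
\item $\WM_{\ell_0}$ holds for all proper smooth schemes over $K$ of dimension less than $n$.
\item $X$ has a projective strictly semi-stable model with a flag such that $\WM_{\ell_0}(X_m)$ holds for $m<n$.
\end{enumerate}
Then Conjecture \ref{conj} holds for $(X,w)$ for all $w$ if and only if $\WM_{\ell_0}(X)$ holds. When it does, $\WM_\ell(X)$ holds for every $\ell\ne p$.
\end{thm}

The excluded primes can be bounded independently of $p$ and $K$.

\begin{thm}\label{C}
For all $n,\nu$ there is a constant $C(n,\nu)$ with the following property. Let $K$ be any $p$-adic field and $\fX\subset\P^N_{\O_K}$ a strictly semi-stable closed subscheme of relative dimension $n$ and degree at most $\nu$, with generic fiber $X$. Suppose that, for some $\ell_0\ne p$ and some flag for $\O(1)$, all of $X_1,\dots,X_n$ satisfy $\WM_{\ell_0}$. Let $\ell\ne p$ be larger than $C(n,\nu)$, and let $\sigma\in I_K$ map to a generator of $\Z_\ell(1)$. Then $H^w(X_\Kb,\Z_\ell)$ and the cokernels of all powers of $\sigma-1$ on it are torsion-free, for every $w$.
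\end{thm}

\begin{rem}
We do not prove Conjecture \ref{conj} itself. By Theorem \ref{A} it is exactly as hard as Deligne's conjecture, which is open in dimension three. For $n\ge4$ we have also been unable to remove the hypothesis on smaller dimensions from Theorem \ref{B}.
\end{rem}

The method is as follows. The $E_1$-page of the weight spectral sequence carries a Laplacian $\Delta$, as in the theory of Hodge--Lefschetz modules of M.~Saito \cite{MS} and Guill\'en--Navarro Aznar \cite{GN}. We show that $\WM_{\ell_0}$ along a flag identifies $E_2$ with the generalized kernel of $\Delta$. The torsion statement then follows if the non-zero eigenvalues of $\Delta$ are $\ell$-adic units for almost all $\ell$. This is not formal, because $\Delta$ involves the inverse of the hard Lefschetz isomorphism, which is not known to be algebraic. The traces of its powers are adelic intersection numbers of motivated cycles in the sense of Andr\'e \cite{An}, and we prove that such numbers are rational. To do so we extract square roots of them geometrically, and then use that a pro-$2$ group has no non-trivial infinitely $2$-divisible element. (Milne's related rationality conjecture for abelian varieties was recently proved by OpenAI; see \cite{Mi}. We do not use it.)

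Section \ref{S2} contains definitions and some lemmas. Section \ref{S3} constructs the square roots, and Section \ref{S4} proves rationality. The Laplacian is studied in Section \ref{S5}. The three theorems are proved in Section \ref{S6}, and Section \ref{S7} gives applications to threefolds.

\section{Preliminaries}\label{S2}

In Sections \ref{S2}--\ref{S4}, a \emph{variety} is a connected smooth projective scheme over $\overline\F_p$. We trivialize Tate twists and write $\langle\ ,\ \rangle$ for the Poincar\'e pairing.

\subsection{Adelic cohomology}
Put $\A^p:=\Q\otimes\prod_{\ell\ne p}\Z_\ell$ and $\A:=\A^p\times W(\overline\F_p)[1/p]$. For a variety $X$, put
\[
H^i(X):=\Bigl(\Q\otimes\prod_{\ell\ne p}H^i(X,\Z_\ell)\Bigr)\times H^i_{\rm cris}(X)[1/p].
\]
The crystalline factor will let us include $p=2$. The groups $H^i(X,\Z_\ell)$ are torsion-free for almost all $\ell$ \cite{Ga}, and Frobenius has the same characteristic polynomial in every component \cite{KM}. Hence $H^*(X)$ is a finite free $\A$-module, and Poincar\'e duality and the K\"unneth formula hold over $\A$. Algebraic classes have $\Q$-coefficients. The K\"unneth projectors are algebraic \cite{KM}.

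The next lemma was announced by Gabber \cite{Ga}.

\begin{lem}\label{HL}
Let $L$ be an ample $\Q$-divisor on a variety $X$ of dimension $n$. Then $L^i\colon H^{n-i}(X)\to H^{n+i}(X)$ is bijective. We denote its inverse by $L^{-i}$.
\end{lem}

\begin{proof}
This holds in each component \cite{WII,KM}, so it suffices to prove it with $\F_\ell$-coefficients for almost all $\ell$. By weak Lefschetz and induction we may take $i=1$ and $n\ge 2$. Replace $L$ by a large multiple and choose a finite field of definition.

Let $Y\in|L|$ be smooth. The kernel of $L$ on $H^{n-1}(X,\F_\ell)$ injects into the kernel of the Gysin map on $H^{n-1}(Y,\F_\ell)$. For almost all $\ell$, the latter is the reduction of a lattice in the vanishing cohomology of $Y$, whose Frobenius polynomial $P_Y\in\Z[T]$ is independent of $\ell$. By \cite[4.5.1]{WII}, for each Frobenius eigenvalue $\alpha$ on $H^{n-1}(X)$ there is a $Y$, defined over an extension of some degree $m$, with $P_Y(\alpha^m)\ne0$. Almost all $\ell$ are prime to these finitely many algebraic integers, so the kernel is zero for almost all $\ell$.
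\end{proof}

\subsection{Motivated numbers}
Let $(X,L)$ be as above. For $\epsilon\in\{0,1\}$, let $H^+_\epsilon$ (resp.\ $H^-_\epsilon$) be the sum of the $H^i(X)$ with $i\equiv\epsilon \bmod 2$ and $i>n$ (resp.\ $i<n$). These modules are dual to each other, and the maps $L^i$ give an isomorphism $\theta_\epsilon\colon H^-_\epsilon\to H^+_\epsilon$. We define
\[
g_L:=\det\theta_0\otimes\det\theta_1\in(\det H_0^+)^{\otimes2}\otimes(\det H_1^+)^{\otimes2}.
\]
It generates this line. It is obtained by antisymmetrizing tensor powers of the $\theta_\epsilon$, so it is an algebraic class on a power of $X$. A \emph{denominator} is an external product of classes $g_L$, for arbitrary pairs $(X,L)$. We use the following variant of Andr\'e's definition.

\begin{defn}
A class $\xi$ is \emph{motivated} if $\xi\times g$ is algebraic for some denominator $g$. Let $R\subset\A$ be the $\Q$-algebra of motivated classes on a point.
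\end{defn}

Motivated classes are stable under sums, external products and algebraic correspondences. Hence motivated correspondences can be composed, and their traces lie in $R$. By Cramer's rule, $\theta_\epsilon^{-1}\otimes\det\theta_\epsilon$ is obtained by antisymmetrizing a tensor product of K\"unneth projectors and copies of $\theta_\epsilon$. So $L^{-i}$ is motivated. So are the primitive projectors and the operator $\Lambda_L$ completing $L$ to an $\mathfrak{sl}_2$-triple, because they are polynomials in $L$, the $L^{-i}$ and the K\"unneth projectors.

The crystalline Frobenius acts by $p^j$ on algebraic classes of degree $2j$. Therefore $R$ is contained in the ring of finite adeles $\A_f=\A^p\times\Q_p$. In Section \ref{S4} we prove:

\begin{thm}\label{R}
We have $R=\Q$.
\end{thm}

By a \emph{segment} we mean a variety $X$ of positive dimension with ample $\Q$-divisors $L_t=L'+tL''$, for $t$ in $I=[t_0,t_1]\cap\Q$ with $t_0,t_1\in\Q$. We allow $L''=0$. We put $\delta(t):=g_{L_t}/g_{L_{t_0}}\in R^\times$.

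\begin{lem}\label{normal}
Let a segment and $x_1,\dots,x_m\in R$ be given. There are a variety $W_0$ of dimension $2k-1\ge5$, algebraic classes $\alpha_i\in H^{2k}(W_0)$, ample $\Q$-divisors $M_t$ depending affinely on $t\in I$, and $c\in\Q_{>0}$ such that
\[
(-1)^{k-1}\langle\alpha_i,M_t^{-1}\alpha_j\rangle=c\,\delta(t)^{-2}x_ix_j .
\]
\end{lem}

\begin{proof}
Let $(Y,M)$ be a polarized variety of dimension $2k-r$. For $f,f'\in H^{2k}(Y)$ killed by $M$, put $\nu_M(f,f'):=(-1)^{k-r}r!\,\langle f,M^{-r}f'\rangle$. By the binomial formula, $\nu$ is multiplicative for external products.

Polarize powers of a polarized variety $(X,L)$ by the sum of the pull-backs of $L$. This sum kills $g_L$, since $L$ acts nilpotently on $H^+_\epsilon$. The number $c_X:=\nu_L(g_L,g_L)$ is non-zero in each component, because the Weyl element of $\mathrm{SL}_2$ carries $H^+_\epsilon$ onto its dual. Over an algebraically closed field of characteristic $0$, the graded space $H^*(X)$ with $L$ and its pairing is determined up to isomorphism by the dimension and the Betti numbers, and it has a model over $\Q$. So $c_X$ lies in $\Q^\times$ and does not depend on $L$.

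Choose a denominator $g$ such that all $x_ig$ are algebraic, and put
\[
f_i:=(x_ig)\times g\times g_{L_{t_0}}\times g_{L_{t_0}}\in H^{2k}(Y),\qquad \dim Y=2k-r .
\]
Here $k\ge4$ and $r>0$. Define $M$ using $L_t$ on the last factor and the defining polarizations on the others. Then $\nu_M(f_i,f_j)=\nu(g,g)^2c_X^2\,\delta(t)^{-2}x_ix_j$. Take $W_0:=Y\times\P^{r-1}$, $\alpha_i:=f_i\times1$ and $M_t:=M+h$, where $h$ is the hyperplane class. The assertion follows from
\[
M_t^{-1}\alpha_j=\sum_{a=0}^{r-1}M^{r-1-a}(M^{-r}f_j)\times(-h)^a.\qedhere
\]
\end{proof}

\subsection{Two elementary lemmas}
The first is Kleiman's method of smoothing cycles \cite{Kl}, with Sommese's argument for connectedness.

\begin{lem}\label{deg}
\begin{enumerate}
\item[(i)] Let $\alpha$ be an algebraic class of positive degree. There is a vector bundle $\cE$ with $\ch(\cE)=\rho+m\alpha$ for some positive integers $\rho,m$.
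\item[(ii)] Let $\dim W=2k+1\ge3$. Let $\cF$ be a bundle of rank $e>k$ which is a direct sum of very ample twists of globally generated bundles. The locus $Z$ where $e-k$ general sections of $\cF$ are dependent is smooth and connected of dimension $k$. Its class is $c_{k+1}(\cF)$, and its ideal is a quotient of $\wedge^{e-k}\cF^\vee$. The Chern classes of its normal bundle $N_Z$ push forward to universal polynomials in those of $\cF$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A multiple of $\alpha$ is a Chern character. On a projective variety, every class in $K_0$ is a vector bundle minus a trivial bundle.

(ii) The sections of $\cF$ generate $1$-jets, so a general map $\O^{e-k}\to\cF$ is transversal to the rank strata. The stratum of corank two has codimension $2k+4$ and is missed. Thus $Z$ is smooth, and it is isomorphic to the zero scheme of a section of the ample bundle $\cF\boxtimes\O(1)$ on $W\times\P^{e-k-1}$. This gives the statements on Chern classes. The ideal is generated by the maximal minors. The complement of the zero scheme is the base of a bundle of affine $(e-1)$-spaces with affine total space, namely the complement of an ample divisor in $\P(\cF\boxtimes\O(1))$. By Artin vanishing its $H^0_c$ and $H^1_c$ vanish, so $Z$ is connected.
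\end{proof}

The second is an abstract form of the $d\delta$-lemma of Merkulov and Guillemin in symplectic geometry; see \cite{Me}.

\begin{lem}\label{dd}
Let $C$ be a finite-dimensional representation of $\mathfrak{sl}_2$ in characteristic $0$, with raising operator $N$ and lowering operator $\Lambda$. Let $d$ be an endomorphism of weight $1$ with $[N,d]=0$ and $d^2=0$, and put $d':=[\Lambda,d]$. Suppose that $N^i\colon H(C,d)_{-i}\to H(C,d)_i$ is bijective for all $i\ge0$. If $A\subset C$ is a subrepresentation with $dd'A=0$, then $dA\subset dd'C$.
\end{lem}

\begin{proof}
We have $[N,d']=d$ and $[\Lambda,d']=0$. So $U:=dA+d'A$ is the subrepresentation generated by $dA$, and it consists of cycles. By hypothesis $H(C,d)$ is a representation of $\mathfrak{sl}_2$. The map $U\to H(C,d)$ is graded and commutes with $N$, hence is equivariant. It kills $dA$, so $U\subset dC$.

Let $b=dc\in U$ be a lowest weight vector of weight $-i$, with $c$ of weight $-i-1$. Then $N^{i+1}c$ is a cycle. After changing $c$ by a cycle, it is a boundary $dN^i(e_0+Ne_1)$, where $e_0$ is a lowest weight vector of weight $-i$. After replacing $c$ by $c-de_1$, we have
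\[
N^{i+1}c=N^ide_0=\tfrac1{i+1}N^{i+1}d'e_0 .
\]
So $c=d'e_0/(i+1)$ and $b\in dd'C$. Since $dd'$ commutes with $N$, we get $U\subset dd'C$.
\end{proof}

\section{Hypersurfaces containing a cycle}\label{S3}

In this section $W$ is a variety of dimension $2k+1$ with $k\ge2$. For a smooth ample divisor $H\subset W$, let $V(H)\subset H^{2k}(H)$ be the orthogonal complement of $H^{2k}(W)$. The projector onto $V(H)$ is motivated. The primitive part of $H^{2k}(H)$ is $P(H)=P(W)\oplus V(H)$, where $P(W)$ is the primitive part of $H^{2k}(W)$.

\subsection{Vanishing cohomology}
Let $Z\subset W$ be smooth and connected of dimension $k$. Let $\widetilde W$ be the blow-up along $Z$, with exceptional divisor $E_Z$, and let $\beta$ be the class of a fiber of $E_Z\to Z$. For an ample $\Q$-divisor $L$ on $W$, put
\[
y(Z,L):=\int_Z\frac{c(N_Z)}{1+L}-\langle[Z],L^{-1}[Z]\rangle\in R .
\]

\begin{lem}\label{y}
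Suppose that $L$ and $L-E_Z$ are very ample and that $I_Z\otimes L$ is globally generated. A general $H\in|L|$ containing $Z$ is smooth. For any smooth such $H$, let $\widetilde H\subset\widetilde W$ be its strict transform and $z$ the projection of $[Z]$ to $V(H)$. Then $V(H)$ is the orthogonal sum of $\A z$ and $V(\widetilde H)$, and
\[
\langle z,z\rangle=y(Z,L)\in R^\times,\qquad y(Z,L)^{-1}=\langle\beta,(L-E_Z)^{-1}\beta\rangle .
\]
\end{lem}

\begin{proof}
Away from $Z$, smoothness is Bertini's theorem. Along $Z$ it holds because a general section of $N_Z^\vee\otimes L$ has no zero. In $H^{2k}(H)$ we have $[Z]=(L^{-1}[Z])|_H+z$, which gives $\langle z,z\rangle=y(Z,L)$.

By the blow-up formula, the image of $H^{2k}(\widetilde W)$ in $H^{2k}(\widetilde H)$ is the orthogonal sum of $H^{2k}(W)$, $\A z$, and the kernel of the push-forward to $H$. By Lemma \ref{HL} the pairing on this image is perfect, so $y(Z,L)\in\A^\times$. As a linear form on $H^{2k}(\widetilde W)$, the coefficient of $z$ is $\pm\langle\ ,\beta\rangle$. Hence $(L-E_Z)^{-1}\beta$ restricts to $\pm z/y(Z,L)$, and the lemma follows.
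\end{proof}

We call a very ample line bundle \emph{Lefschetz} if the divisors in its linear system with worse singularities than one ordinary double point form a set of codimension at least two.

\begin{rem}\label{Lef}
Let $W'\to W$ be a birational morphism of varieties, $D$ very ample on $W$, and $A$ very ample on $W'$. Then $A+2D$ is Lefschetz. Indeed, the sections vanishing to order two at a general point have arbitrary quadratic term there, and they generate $1$-jets at all other points. So the generic singular divisor has one ordinary double point, and the singular divisors form an irreducible set.
\end{rem}

\begin{lem}\label{Frob}
Let $L$ be Lefschetz on $W$, and suppose that $V(H)$ has even rank for smooth $H\in|L|$. Every dense open subset of $|L|$ contains a smooth $H$, defined over a finite field, whose Frobenius has no eigenvalue $\pm1$ on $V(H)(k)$.
\end{lem}

\begin{proof}
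Fix $\ell\ne p$. By Deligne, the geometric monodromy group of the family of all smooth members is either open in the orthogonal group of $V(H)$, or the Weyl group of an irreducible root system of type $A$, $D$ or $E$ spanning $V(H)$; see \cite[4.4.1, 4.4.9]{WII}, and \cite[4.2]{WII} for $p=2$. In either case it contains an element without eigenvalues $\pm1$. For an open subgroup this is clear. For $A_{2m}$, $E_6$, $E_8$ take a Coxeter element, and for $D_{2m}$ a product of negative cycles of lengths $2$ and $2m-2$. The condition is open and invariant under conjugation, so Chebotarev's theorem applies.
\end{proof}

\subsection{Transport of determinants}
The following is a case of Andr\'e's deformation principle \cite{An}. We need it without inverting any element of $R$, so we give a direct proof.

\begin{prop}\label{transport}
Let $L$ be Lefschetz, let $H_0,H_1\in|L|$ be smooth, and let $b$ be the rank of $P(H_0)$. There is a motivated correspondence $\tau$ from $H_0^b$ to $H_1^b$ which induces an isometry $\det P(H_0)\to\det P(H_1)$ in every $\ell$-adic component, $\ell\ne p$.
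\end{prop}

\begin{proof}
By joining both to a general third member, we may assume that $H_0$ and $H_1$ lie in a Lefschetz pencil. Let $B$ be its base locus.

\emph{Step 1: a semi-stable model.} Near a double point the pencil has an equation $\sum_{i=1}^kx_ix_{k+i}+x_0^2+a_1x_0+a_2=0$, where $a_1,a_2$ are functions on the base \cite[XV, 1.3]{SGA}. Choose a finite separable cover $C\to\P^1$ splitting all these quadratic polynomials in $x_0$. Pull the pencil back to $C$ and repeatedly blow up the singular points of the total space. We get a strictly semi-stable family $\pi\colon\cX\to C$. Each singular fiber is a chain. It consists of the main component, some $\P^1$-bundles over a smooth quadric $Q'$ of dimension $2k-1$, and a smooth quadric $Q$ of dimension $2k$. Consecutive components meet in copies of $Q'$.

Let $j\colon\cB=B\times C\hookrightarrow\cX$ be the inclusion. Choose a $\pi$-ample $\Q$-divisor $A=\cB-\sum a_EE$, where $E$ runs over the exceptional components.

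Fix $\ell\ne p$. The local monodromy is unipotent, and it is finite by the Picard--Lefschetz formula, so it is trivial. By the decomposition theorem \cite{BBD},
\[
R\pi_*\Q_\ell\cong\bigoplus_i(\cH^i\oplus S^i)[-i]
\]
with $\cH^i$ lisse and $S^i$ punctual. Write $\cH^{2k}=\cP\oplus A\cH^{2k-2}$, with $\cP$ the primitive part. It is orthogonal, so $\det\cP$ has order at most two. After an \'etale cover of $C$ which does not depend on $\ell$, we may assume that $\det\cP$ is constant.

\emph{Step 2: lifting $\cP$.} Following Deligne \cite{De}, we find a class $\iota\in H^{2k}(\cX,\pi^*\cP^\vee)$ which induces the inclusion $\cP\subset\cH^{2k}$ and satisfies
\begin{equation}\label{eigen}
A\cup\iota=\psi\cup\iota\quad\text{for some }\psi\in H^2(C,\End\cP).
\end{equation}
The perverse filtration has graded pieces in degrees $0,-1,-2$ on $H^{2k}(\cX,\pi^*\cP^\vee)$, and in degrees $2,1,0$ on $H^{2k+2}(\cX,\pi^*\cP^\vee)$. Start with any lift $\iota$. The degree $2$ part of $A\cup\iota$ is zero by primitivity. By relative hard Lefschetz, changing $\iota$ in degree $-1$ kills the degree $1$ part. What remains lies in $H^2(C,\cP^\vee\otimes\cH^{2k})$, and changing $\iota$ in degree $-2$ kills its component along $A\cH^{2k-2}$.

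\emph{Step 3: singular fibers.} Let $\cX_u$ be a singular fiber. By \eqref{eigen}, $A$ kills the image of $\iota_u\colon\cP_u\to H^{2k}(\cX_u)$. Since $k\ge2$, an ample class acts injectively on $H^{2k}$ of $Q'$ and of the $\P^1$-bundles. So $\iota$ vanishes on these, and it is primitive on $Q$.

Let $\eta\in H^{2k}(\cX_u)$ come from a generator of $H^{2k}_c(Q\setminus Q')$. It is killed by $A$, so its specialization $\bar\eta$ lies in $\cP_u$. The class $\eta-\iota_u(\bar\eta)\in S^{2k}_u$ is killed by $A$, hence is zero by relative hard Lefschetz. Therefore $\iota|_Q$ is the orthogonal projection onto the line spanned by $\bar\eta$, and the restriction of $\iota$ to the main component kills $\bar\eta$.

\emph{Step 4: the number $h:=\int_C\tr\psi$ is rational and independent of $\ell$.} Let $\iota^2\in H^{4k}(\cX)$ be the contraction of $\iota\cup\iota$ by the form on $\cP^\vee$. Then $h=\int_\cX A\cup\iota^2$. By Step 3, $\int_E\iota^2$ is $1$ for the quadrics $Q$ and $0$ for the other exceptional components. It remains to compute $\int_\cB\iota^2$.

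Primitive classes vanish on $B$, so only the K\"unneth component of $\iota|_\cB$ in $H^{2k-1}(B)\otimes H^1(C,\cP^\vee)$ contributes. This component is the map
\[
\rho\colon H^{2k-1}(B)\to H^1(C,\cP^\vee),\qquad\rho(x)=\pi_*(\iota\cup j_*x),
\]
and $\int_\cB\iota^2=\pm\tr(\rho^*\rho)$. Here and below the signs do not depend on $\ell$.

If $x$ comes from $H^{2k-1}(W)$, then $j_*x=A\cup x$. So $\rho(x)=\psi\cup\pi_*(\iota\cup x)$, which is zero since $\pi_*(\iota\cup x)$ has degree $-1$. Now let $x,x'$ be orthogonal to $H^{2k-1}(W)$. Then $j_*x$ vanishes on the smooth members of the pencil. It also vanishes on the singular ones, since the vanishing cycles are non-zero and so specialization is injective on $H^{2k+1}$. Hence it has a class in $H^1(C,\cH^{2k})$. As $j_*x$ is orthogonal to $H^1(C)\otimes H^{2k}(W)$, this class lies in $H^1(C,\cP)$ and equals $\rho(x)$. The normal bundle of $\cB$ is the pull-back of $L\boxtimes\O_{\P^1}(-1)$, so
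\[
\langle\rho(x),\rho(x')\rangle=\pm\langle j_*x,j_*x'\rangle=\pm\deg(C/\P^1)\langle x,x'\rangle .
\]
Thus $\int_\cB\iota^2=\pm\deg(C/\P^1)\,(b_{2k-1}(B)-b_{2k-1}(W))$.

\emph{Step 5: the fiber power.} Blowing up the components of the singular fibers of the $b$-th fiber power of $\cX$ over $C$ gives a variety $\cX_b$ \cite{GS,Ha}. The locus smooth over $C$ is not modified. Define $\xi\in H^{2kb}(\cX_b,\Q_\ell)$ by evaluating $\pr_1^*\iota\cup\dots\cup\pr_b^*\iota$ on a generator of $\det\cP\subset\cP^{\otimes b}$.

Let $E_{u,i}$ be the component over $u$ with $Q$ in the $i$-th place and the main component elsewhere. By Step 3, $\xi$ vanishes on all other components of the singular fibers. Take a divisor $D$ supported on the singular fibers which is ample relative to the fiber power. By adding multiples of the $\pr_i^*Q$, we may assume that no $E_{u,i}$ occurs in $D$. Then $D\cup\xi=0$.

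Let $F$ be the class of a fiber. For $m'\gg m\gg0$, the class $A_b:=m\sum_i\pr_i^*A+D+m'F$ is ample. By \eqref{eigen},
\[
A_b\cup\xi=(mh+m')F\cup\xi=(mh+m')\,i_{0*}i_0^*\xi,
\]
where $i_0,i_1$ are the inclusions of fibers $H_0^b,H_1^b$. So $\tau:=(mh+m')\,i_1^*A_b^{-1}i_{0*}$ sends $i_0^*\xi$ to $i_1^*\xi$. These classes generate the determinants, and both have self-intersection $\int\xi^2F$. By Step 4, $\tau$ is motivated.
\end{proof}

\subsection{Square roots}

\begin{defn}
An element $y\in R^\times$ is \emph{good} if there are $r\in\Q_{>0}$ and $s\in R$ such that $y=rs^2$ in $\A^p$, and the component $y_p\in\Q_p$ satisfies $v_p(y_p)\equiv v_p(r)\bmod2$.
\end{defn}

\begin{prop}\label{compare}
Let $L$ be Lefschetz on $W$, with $V(H)$ of odd rank. For $i=0,1$, let $Z_i\subset W$ be smooth and connected of dimension $k$, with $I_{Z_i}\otimes L$ globally generated and $L-E_{Z_i}$ Lefschetz. Then $y(Z_0,L)/y(Z_1,L)$ is good.
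\end{prop}

\begin{proof}
Put $y_i:=y(Z_i,L)$, and let $2m+1$ be the rank of $V(H)$. By Lemmas \ref{y} and \ref{Frob}, there are smooth $H_i\supset Z_i$ such that the Frobenius $\Phi_i$ on $V(\widetilde H_i)(k)$ has no eigenvalue $\pm1$. By the Weil conjectures, $r_i:=\det(\Phi_i-\Phi_i^{-1})$ is a positive rational number, the same in every component. The skew operator $\Phi_i-\Phi_i^{-1}$ gives a motivated class $\omega_i\in\wedge^2V(\widetilde H_i)$. The square of a Pfaffian is a determinant, so
\[
e_i:=z_i\wedge\omega_i^m\in\det V(H_i)\quad\text{satisfies}\quad\langle e_i,e_i\rangle=c\,r_iy_i,
\]
where $c\in\Q^\times$ does not depend on $i$.

Consider the motivated endomorphism of $\det P(W)$ given by wedging with $e_0$, applying $\tau$, contracting with $e_1/\langle e_1,e_1\rangle$, and projecting to $\det P(W)$. Let $s\in R$ be its trace. Since $\tau$ is an isometry, $r_0y_0=s^2r_1y_1$ in $\A^p$.

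By integral Poincar\'e duality \cite{Be}, the discriminant of $H^{2k}_{\rm cris}(H_i)[1/p]$ has even valuation. The form on the summand coming from $W$ does not depend on $i$. So $r_0y_0$ and $r_1y_1$ have $p$-adic valuations of the same parity.
\end{proof}

\section{Rationality of motivated numbers}\label{S4}

\subsection{Good elements near $1$}

\begin{prop}\label{near}
Let a segment and $x_1,\dots,x_m\in R$ be given. There is $\varepsilon>0$ such that
\[
1-\delta(t)^{-2}\sum_{i,j}\mu_{ij}x_ix_j
\]
is good for all $t\in I$ and all positive semi-definite symmetric rational matrices $\mu$ with $|\mu_{ij}|<\varepsilon$.
\end{prop}

\begin{proof}
Take $W_0$, $M_t$, $\alpha_i$ from Lemma \ref{normal}. After multiplying the $\alpha_i$ by a common integer, there are bundles $\cE_i$ of rank $\rho>k$ with $\ch(\cE_i)=\rho+\alpha_i$.

Let $T$ be the blow-up of $\P^2$ at $8m$ points, with an ample divisor $h$ of the same degree on all exceptional curves. Differences of pairs of these curves give $4m$ orthogonal classes of square $-2$, orthogonal to $h$. By diagonalization and the four-square theorem, every positive semi-definite rational matrix $\lambda$ is $(-B_i\cdot B_j)$ for some $B=(B_1,\dots,B_m)$ in their $\Q$-span. We consider only $|\lambda_{ij}|\le1$, so that $B$ is bounded.

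On $W:=W_0\times T$, put $D:=a(M_t+h)$, $L:=dD$, and
\[
\cF_B:=\bigoplus_i\bigl(\cE_i(D+B_i)\oplus\O(D-B_i)^{\oplus\rho}\bigr).
\]
This is a formal sum of $\Q$-twisted bundles, of rank $e:=2m\rho$. The even integer $d\ge2e+7$, and then the large integer $a$, will be chosen independently of $t$ and $B$.

\emph{Step 1: construction of cycles.} Fix a globally generated line bundle $D_0$ such that all $\cE_i(D_0)$ and $\cE_i^\vee(D_0)$ are globally generated. For $a$ large, the classes $D-D_0\pm B_i$ are ample for all $t$ and $B$. Given $t$ and $B$, there is a finite cover $W'\to W$ by a variety on which $D$ and the $B_i$ are line bundles and $D-D_0$, $D-D_0\pm B_i$ are very ample. Indeed, take a Bloch--Gieseker cover \cite{BG} and compose it with a power of Frobenius.

Lemma \ref{deg}, applied to $\cF_B$ and $\cF_0$, gives subvarieties $Z_B,Z_0\subset W'$. The bundles $\cF_B^\vee(2D)$ and $\cF_0^\vee(2D)$ are globally generated, so the ideals of $Z_B$ and $Z_0$ twisted by $2eD$ are too. By Remark \ref{Lef}, the positivity hypotheses of Proposition \ref{compare} hold for $(W',L)$. They also hold for $L-2E$ on the blow-up of $W'$ at a point outside $Z_B\cup Z_0$, with exceptional divisor $E$. This blow-up does not change $y(Z_B,L)$ or $y(Z_0,L)$.

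In both cases the line bundle is divisible by $2$. So its smooth divisors $H$ have even Euler characteristic, and the rank of $V(H)$ is congruent to $b_{2k}$ of the ambient variety modulo $2$. It is therefore odd in one of the two cases. We conclude that $y(Z_B,L)/y(Z_0,L)$ is good.

\emph{Step 2: computation.} We have $\ch(\cF_B(-D))=\sum_i(2\rho+\rho B_i^2+\alpha_ie^{B_i})$. As $k\ge3$, this gives
\[
[Z_B]=\zeta+D\gamma,\qquad\zeta:=(-1)^kk!\sum_i\alpha_iB_i,
\]
where $\gamma$ is a polynomial in $D$, the $\alpha_i$ and the $B_i$. Since $hB_i=0$, we have $L^{-1}(\alpha_iB_i)=(ad)^{-1}(M_t^{-1}\alpha_i)B_i$. Also $L^{-1}$ commutes with pull-back to $W'$. Apart from $\langle\zeta,L^{-1}\zeta\rangle$, every term of $y(Z_B,L)$ is the degree of a fixed polynomial in $D$, the $\alpha_i$ and the $B_i$. Hence
\[
\frac{(-1)^k\,y(Z_B,L)}{\deg(W'/W)}=P_0(t)+\sum P_{ij}(t)\lambda_{ij}-c'\delta(t)^{-2}\sum\lambda_{ij}x_ix_j ,
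\]
where $c'\in\Q_{>0}$ and $P_0,P_{ij}\in\Q[t]$ do not depend on $B$.

As $a\to\infty$ we have $P_0(t)=f(d)D^{2k+1}+O(a^{2k})$, where $f(d)=\binom e{k+1}d^k+O(d^{k-1})$. So we may choose $d$ and then $a$ such that $P_0>0$ on $[t_0,t_1]$. For small $\mu$, put
\[
\kappa:=\frac{P_0(t)}{c'-\sum P_{ij}(t)\mu_{ij}},\qquad\lambda:=\kappa\mu .
\]
Then $\kappa$ is positive and bounded, and the expression above equals $c'\kappa\,(1-\delta(t)^{-2}\sum\mu_{ij}x_ix_j)$. For $B=0$ it equals $P_0(t)\in\Q_{>0}$. Step 1 finishes the proof.
\end{proof}

\begin{cor}\label{cone}
\begin{enumerate}
\item[(i)] The good elements form the group $\Gamma:=\Q_{>0}\cdot R^{\times2}$.
\item[(ii)] Let $\Omega\subset R$ be a finite-dimensional $\Q$-subspace, with a norm on $\Omega\otimes\R$. There are $c>0$ and finitely many $x'_j\in R$ such that every $1-e$, with $e\in\Omega$ and $\|e\|\le c$, is a combination of the $x_j'^2$ with bounded non-negative rational coefficients.
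\end{enumerate}
\end{cor}

\begin{proof}
(i) It suffices to show that $R\to\A^p$ is injective. Let $x$ be in the kernel. For large odd $n$, the element $1-p^{-n}x^2$ is good. The corresponding $r$ is a square in every $\Q_\ell$ with $\ell\ne p$, hence in $\Q$. So $v_p(1-p^{-n}x_p^2)$ is even for all large odd $n$, which forces $x_p=0$.

(ii) For $e\in R$ and a large integer $n$ we have $n-e^2=rs^2$ with $r>0$. Thus $n+1\pm2e=(1\pm e)^2+rs^2$. Apply this to a basis of $\Omega$ and take convex combinations.
\end{proof}

\subsection{Stably good elements}
Let $\cG$ be the set of $g\in R\otimes_\Q\R$ with the following property: for every finite-dimensional $\Q$-subspace $\Omega\subset R$ with $g\in\Omega\otimes\R$, all elements of $\Omega$ sufficiently close to $g$ lie in $\Gamma$. This set is stable under multiplication by $\Gamma$ and by $\R_{>0}$.

\begin{prop}\label{stable}
For $x\in R$, we have $1+\tau x^2\in\cG$ for all sufficiently small real $\tau\ge0$.
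\end{prop}

\begin{proof}
It suffices to show, for every $x\in R$, that $a-x^2\in\cG$ for all large real $a$. Indeed, the case $x=0$ gives $1\in\cG$. If $n-x^2=rs^2$, then $a+x^2=r((a+n)/r-s^2)$.

By Lemmas \ref{normal} and \ref{deg}, there are $W,L,Z$ as in Lemma \ref{y} with $(-1)^k\langle[Z],L^{-1}[Z]\rangle\in c_0x^2+\Q$ and $c_0\in\Q_{>0}$. Then
\[
(-1)^k\,t\,y(Z,tL)=c_0\,y_t,\qquad y_t:=P(t)-x^2,
\]
where $P\in\Q[t]$ has degree $k+1$ and positive leading coefficient. Choose a rational $t_0\ge1$ such that $P$ increases on $[t_0,\infty)$ and $y_t\in\Gamma$ for rational $t\ge t_0$. Then $y_t=(P(t)-P(t_0))+r_0s_0^2$ with $r_0>0$.

Consider the segment $L_t=tL-E_Z$ on $\widetilde W$, with $t_1$ arbitrary. Lemma \ref{y} gives $y(Z,tL)^{-1}=\langle\beta,L_t^{-1}\beta\rangle$ for integers $t\ge1$. In each component both sides are rational functions of $t$, so this holds for rational $t\ge1$. By Cramer's rule, $J(t):=t\,\delta(t)/y_t$ is a polynomial in $t$. Its values lie in $R$, hence so do its coefficients.

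Let $\Omega$ contain $1$ and $x^2$, and take $c$ from Corollary \ref{cone} (ii). For $t\in I$, $\|e\|\le c$ and rational $\varepsilon>0$, we have
\[
\frac{y_t-\varepsilon(1-e)}{y_t}=1-\delta(t)^{-2}\cdot\varepsilon\,t^{-2}J(t)^2\,y_t\,(1-e).
\]
The right-hand side has the form in Proposition \ref{near}, with a fixed list of $x_i$ and with $\mu=O(\varepsilon)$ uniformly in $t$ and $e$. So there is one $\varepsilon\in(0,1)$ such that $P(t)-\varepsilon-x^2+\varepsilon e\in\Gamma$ for all such $t$ and $e$. The values $P(t)$ are dense in $[P(t_0),P(t_1)]$. Thus, for real $a\in[P(t_0),P(t_1)-1]$, all elements of $\Omega$ near $a-x^2$ are good. Since $t_1$ is arbitrary and $t_0$ does not depend on $\Omega$, we are done.
\end{proof}

\subsection{Proof of Theorem \ref{R}}
For a ring $S$, put $S[i]:=S[T]/(T^2+1)$, with norm $\Nm(v)=v\bar v$. Let $U(S)$ be the group of elements of norm $1$.

Let $x\in R$. By Proposition \ref{stable}, for every sufficiently small rational $\varepsilon>0$ the element
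\[
u:=\frac{1+i\varepsilon x}{1-i\varepsilon x}\in U(R)
\]
is defined and satisfies
\begin{equation}\label{path}
\Nm(1+\rho u)=\frac{(1+\rho)^2+(1-\rho)^2\varepsilon^2x^2}{1+\varepsilon^2x^2}\in\cG\qquad(0\le\rho\le1).
\end{equation}

We claim that $u\in U(\Q)\,U(R)^m$ for every power $m$ of $2$. Suppose that $u=u_0v^m$ with $u_0\in U(\Q)$ and $v\in U(R)$. For $c\in\mathbb C=\R[i]$, put
\[
f(c):=\Nm(1-cv),\qquad g(c):=\Nm\bigl(1+cv+\dots+(cv)^{m-1}\bigr).
\]
Choose $c_1$ with $c_1^m=-u_0$. For $c$ on the line segment from $0$ to $c_1$, we have $f(c)g(c)\in\cG$ by \eqref{path}. So $f(c')g(c'')\in\Gamma$ for all $c',c''\in\Q(i)$ in a disc around $c$. On that disc, $f(c')$ is a unit whose class modulo $\Gamma$ is constant. Since $f(0)=1$, connectedness gives $f(c')\in\Gamma$ for $c'$ near $c_1$.

Take such a $c'$ in $U(\Q)$, put $w:=-c'v$, and write $\Nm(1+w)=rs^2$. Since $R\subset\A_f$, the positive rational number $r$ is everywhere a local norm. So $r=a\bar a$ with $a\in\Q(i)$. Then $v':=(1+w)/(as)$ lies in $U(R)$, and $v'^2=w\bar a/a\in U(\Q)v$. This proves the claim.

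Put $\widehat U:=\prod_\ell U(\Z_\ell)$, over all primes $\ell$. We have $U(\A_f)=U(\Q)\widehat U$, and $U(\Q)\cap\widehat U$ is finite. So the claim gives
\[
u=u_0u'\quad\text{with}\quad u_0\in U(\Q),\quad u'\in\bigcap_j\widehat U^{2^j}.
\]
The group $U(\Z_2)$ is pro-$2$, so $u'_2=1$. Thus $u_2=u_0$ and $x_2\in\Q$. After subtracting a rational number from $x$, we may assume that $x_2=0$. Then $u_0=1$ for every small $\varepsilon$. So for each prime $\ell$, the component $u_\ell$ lies in the closed subgroup $\bigcap_jU(\Z_\ell)^{2^j}$, which does not contain $-1$. If $x_\ell\ne0$, then $u_\ell\to-1$ for $\varepsilon=\ell^{-n}$ and $n\to\infty$, a contradiction. Hence $x=0$. \qed

\section{The Laplacian of the weight spectral sequence}\label{S5}

Let $\fX$ be a projective strictly semi-stable scheme over $\O_K$, purely of relative dimension $n$, with generic fiber $X$. Let $G$ be a finite group acting on $\fX$ over $\O_K$, and $L$ a $G$-invariant ample line bundle. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of the geometric special fiber. The weight spectral sequence \cite{RZ,Sa} is
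\[
E_1^{v,w}=\bigoplus_{i\ge\max(0,-v)}H^{w-2i}(Y^{(v+2i)})(-i)\Rightarrow H^{v+w}(X_\Kb).
\]
It exists with coefficients in $\Z_\ell$ and $\Q_\ell$, and over $\Q_\ell$ it degenerates at $E_2$. The differential $d=d_1$ is a signed sum of restriction and Gysin maps. The operator $\sigma-1$ induces a map $N\colon E_1^{v,w}\to E_1^{v+2,w-2}$ which commutes with $d$ and is the identity on common summands. The statement $\WM_\ell(X)$ says that all $N^i\colon E_2^{-i,w+i}\to E_2^{i,w-i}$ are bijective over $\Q_\ell$. See \cite[Section 4]{KI} for these facts.

The group $G$ acts on $E_1$ by signed pull-backs, commuting with $d$, $N$ and $L$. Let $E$ be the space of $G$-invariants in the total $E_1$-page over $\Q_\ell$, and $E^j$ its part of total degree $j$.

\subsection{Harmonic models}
The operators $N$ and $L$ define commuting actions of $\mathfrak{sl}_2$ on $E$, with weights $v$ and $j-n$. Let $\Lambda_N,\Lambda_L$ be the lowering operators, and put
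\[
d':=[\Lambda_N,d],\qquad d'':=[\Lambda_L,d],\qquad d^*:=[\Lambda_L,d']=[\Lambda_N,d''],\qquad\Delta:=dd^*+d^*d .
\]
The operator $d$ is a highest weight vector of weight $(1,1)$. So $d,d',d'',d^*$ span a quotient of the tensor product of the two standard representations. The symmetric square of this tensor product is the sum of an irreducible representation of highest weight $(2,2)$ and a trivial one. Since $d^2=0$, the anticommutator kills the first summand. Hence all anticommutators of the four operators are multiples of $\Delta$, we have $dd'=-d'd$, and $\Delta$ commutes with both copies of $\mathfrak{sl}_2$. Clearly $\Delta$ commutes with $d$.

The operator $\Delta$ and the projector onto $G$-invariants are the $\ell$-adic components of motivated correspondences. By Theorem \ref{R}, the characteristic polynomial of $\Delta$ on $E$ is
\[
T^aQ(T)\in\Q[T],\qquad Q(0)\ne0,
\]
independently of $\ell$. Write $E=M\oplus M'$, where $M$ is the generalized kernel of $\Delta$ and $\Delta$ is invertible on $M'$. The complex $M'$ is contracted by $d^*\Delta^{-1}$. So $a\ge\dim H^*(X_\Kb,\Q_\ell)^G$, with equality if and only if $dM=0$. By comparison with singular cohomology, the right-hand side is also independent of $\ell$.

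\begin{defn}
We call $(\fX,G)$ \emph{harmonic} if $dM=0$ for one, equivalently every, $\ell\ne p$. We call $\ell\ne p$ \emph{regular} if it does not divide $|G|$, the module $E_{1,\Z_\ell}$ is torsion-free and stable under $\Lambda_N$ and $\Lambda_L$, and $Q\in\Z_\ell[T]$ has unit constant term.
\end{defn}

By \cite{Ga} and Lemma \ref{HL}, almost all $\ell$ are regular.

\begin{prop}\label{harm}
Suppose that $(\fX,G)$ is harmonic. Then $H^w(X_\Kb,\Q_\ell)^G$ satisfies Deligne's conjecture for all $w$ and $\ell\ne p$, and the family $H^w(X_\Kb,\F_\ell)^G$ satisfies the conclusion of Conjecture \ref{conj}. For regular $\ell$, the module $H^w(X_\Kb,\Z_\ell)^G$ and the cokernels of the powers of $\sigma-1$ on it are torsion-free.
\end{prop}

\begin{proof}
Over $\Q_\ell$ we have $E_2^G=M$, which is a representation of $\mathfrak{sl}_2$. This gives the first assertion.

Let $\ell$ be regular. Then $T^a$ and $Q$ generate the unit ideal of $\Z_\ell[T]$. So the decomposition $M\oplus M'$ and the contraction of $M'$ are defined over $\Z_\ell$. Thus $E^G_{2,\Z_\ell}$ is a direct summand of $E_{1,\Z_\ell}$, compatibly with $N$. It is torsion-free, and $N^i$ maps its part $v=-i$ isomorphically onto its part $v=i$. The higher differentials on it vanish, since they do so over $\Q_\ell$.

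Therefore every $H^w(X_\Kb,\Z_\ell)^G$ has a filtration with free graded pieces, lowered by two steps by $\sigma-1$, such that $(\sigma-1)^i$ maps the $i$-th piece isomorphically onto the $(-i)$-th. By \cite[Lemma 2.10]{KI}, the cokernels are torsion-free. The reduction of this filtration is the monodromy filtration of $H^w(X_\Kb,\F_\ell)^G$. Its $i$-th piece is killed by the characteristic polynomial of Frobenius on $E_1^{-i,w+i}$, which is independent of $\ell$ and has roots of absolute value $q^{(w+i)/2}$.
\end{proof}

\subsection{A criterion for harmonicity}

\begin{prop}\label{crit}
Fix $\ell\ne p$. Suppose that $(\fX,G)$ is not harmonic, and let $j$ be minimal with $dM^j\ne0$. Then $j\le n-1$, and the following hold.
\begin{enumerate}
\item[(i)] If $G$ is trivial, then $\WM_\ell(X_{j+1})$ fails for every flag.
\item[(ii)] If $j=n-1$, then Deligne's conjecture fails for $H^*(X_\Kb,\Q_\ell)^G$.
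\end{enumerate}
\end{prop}

\begin{proof}
We have $\dim M^i=\dim H^i(X_\Kb,\Q_\ell)^G$ if and only if $d$ vanishes on $M^{i-1}$ and $M^i$. This holds for $i<j$ and fails for $i=j+1$. Both dimensions are symmetric under $i\mapsto2n-i$. Hence $r:=n-j\ge1$ and $dM^{2n-j}=0$.

For $x\in M^j$ we have $L^rdx=dL^rx=0$, so $\Lambda_Ldx=0$. Also $d\Lambda_Lx=0$ by minimality of $j$. Thus $d''$, and therefore $d^*$, vanishes on $M^j$.

Put $A:=M^j\cap\Ker\Delta$. We claim that $dA\ne0$. Since $\Delta$ is nilpotent on $M^j$, there is $x\in M^j$ with $dx\ne0$ and $d\Delta x=0$. The element $L^r\Delta x=dd^*L^rx$ is a boundary. By the hard Lefschetz theorem for $X_\Kb$, so is $\Delta x$. There are no non-zero boundaries in $M^j$, so $x\in A$.

For $x\in A$ we have
\[
\Lambda_Ldd'x=(d''d'+dd^*-d'd\Lambda_L)x=(d''d'+d'd'')x=0,
\]
because the last operator is a multiple of $\Delta$. So $dd'A$ consists of $L$-primitive classes of degree $j+2$.

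If $j=n-1$, this means that $dd'A=0$, and we put $\overline E:=E$. In case (i), let $\overline E$ be the $E_1$-page of $\fX_{j+1}$. Restriction $E\to\overline E$ commutes with $d$, $N$ and $\Lambda_N$. By weak Lefschetz on the strata, it is bijective in degrees at most $j$ and injective in degree $j+1$. It kills primitive classes of degree $j+2$. Indeed, the Gysin map back to $E$ is injective in that degree, and the composite is a multiple of $L^{n-j-1}$.

In both cases $dd'A=0$ in $\overline E$. Suppose that the cohomology of $\overline E$ satisfies Deligne's conjecture. Lemma \ref{dd} gives $dA\subset dd'\overline E^{j-1}$, and hence $dA\subset dd'E^{j-1}$. Projecting to $M$, we find $dA\subset d'dM^{j-1}=0$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{S6}

Both conjectures pass to direct summands and are insensitive to finite extensions of $K$ \cite[Remark 3.5]{KI}. The hypothesis (2) of Theorem \ref{B} passes to finite extensions, since a scheme over such an extension can be viewed over $K$.

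\subsection{Proof of Theorem \ref{B}}
We first assume $\WM_{\ell_0}(X)$, and prove Conjecture \ref{conj} and all $\WM_\ell(X)$.

In the case (3), the model is harmonic by Proposition \ref{crit} (i), and Proposition \ref{harm} applies. The case (1) is contained in the case (2), as Deligne's conjecture is known in dimension at most two \cite{RZ,dJ}.

Consider the case (2). We may assume that $X$ is geometrically connected. We use de Jong's equivariant alterations in the form of \cite[Proposition 4.4.1]{Vi}. After a finite extension of $K$, there are a projective strictly semi-stable $\fX'$, a finite group $G$ acting faithfully on it over $\O_K$, and a $G$-invariant morphism $f\colon X'\to X$ from its generic fiber with $K(X')^G=K(X)$. We may assume that $\fX'$ has a flag for a $G$-invariant ample $L$.

We claim that $H^*(X'_\Kb,\Q_{\ell_0})^G$ satisfies Deligne's conjecture. Its degree $w$ part is $H^w(X_\Kb,\Q_{\ell_0})\oplus C^w$, where $C^w$ is the kernel of $f_*$. Choose a dense affine open subset of $X$ over which $f$ is a $G$-torsor. The classes in $C^w$ vanish on its preimage. Let $D$ be a resolution of the complement of this preimage, which is a divisor. By \cite[8.2.8]{HIII}, $C^w$ lies in the image of the Gysin map from $H^{w-2}(D_\Kb,\Q_{\ell_0})(-1)$. Since $C^w$ is a direct summand of the cohomology of $X'$, it is a quotient of this space. By $\WM_{\ell_0}(D)$, the maps $N^i$ between opposite weight-graded pieces of $C^w$ are surjective. As $C^w$ is dual to $C^{2n-w}$, they are bijective. This proves the claim.

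Now take $\ell=\ell_0$. Proposition \ref{crit} (i), for $\fX'$ with the trivial group, shows that $d$ vanishes on the generalized kernel of $\Delta$ in degrees at most $n-2$. The same then holds for its $G$-invariants. By the claim and Proposition \ref{crit} (ii), $(\fX',G)$ is harmonic. The cohomology of $X$ is a direct summand of the $G$-invariant cohomology of $X'$, over $\Q_\ell$, and over $\F_\ell$ if $\ell\nmid|G|$. So Proposition \ref{harm} gives the result.

Conversely, assume Conjecture \ref{conj} for $X$ and all $w$. Then $\WM_\ell(X)$ holds for almost all $\ell$; see the proof of \cite[Proposition 3.9 (ii)]{KI}. By what we have proved and induction on the dimension, the hypothesis (2) or (3) holds with any $\ell\ne p$ in place of $\ell_0$. Applying the first part with one large $\ell$, we obtain $\WM_{\ell_0}(X)$. \qed

\subsection{Proof of Theorem \ref{A}}
The implication from (b) to (a) follows from Theorem \ref{B} (2) by induction on the dimension.

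Assume (a). By Theorem \ref{B} (2), Conjecture \ref{conj} holds in dimension at most $n$. For general $X$, an alteration and Poincar\'e duality reduce us to the case where $X$ is projective and connected, $\dim X>n$, and $w\le n$. Let $Y$ be a smooth linear section of dimension $n$. By comparison with singular cohomology, hard Lefschetz holds for $X_\Kb$ over $\F_\ell$ for almost all $\ell$. For these $\ell$, the representation $H^w(X_\Kb,\F_\ell)$ is a direct summand of $H^w(Y_\Kb,\F_\ell)$. \qed

\subsection{Proof of Theorem \ref{C}}
Take $G$ trivial and $L=\O(1)$. By Proposition \ref{crit}, the model is harmonic. By Proposition \ref{harm}, it suffices to bound the primes which are not regular.

The module $E_{1,\Z_\ell}$ and the operators $d,N,L,\Delta$ depend only on the ordered tuple of components of the geometric special fiber. The same formulas define them for any tuple of smooth $n$-dimensional subvarieties of a projective space whose $(m+1)$-fold intersections are smooth of dimension $n-m$ or empty. For such a tuple over the algebraic closure of a finite field, almost all $\ell$ are regular, by Lemma \ref{HL} and Theorem \ref{R}.

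A tuple of total degree at most $\nu$ spans a linear space of bounded dimension. So these tuples are parametrized by finitely many integral schemes $S$ of finite type over $\Z$, over which all the intersections are smooth and projective. By smooth and proper base change, the isomorphism class of $(E_{1,\Z_\ell},d,N,L)$ is constant on $S[1/\ell]$. Choose one closed point on each $S$. Let $C(n,\nu)$ exceed their residue characteristics and all their non-regular primes. \qed

\section{Applications to threefolds}\label{S7}

\begin{cor}
Let $X$ be a proper smooth threefold over $K$. Suppose that $H^3(X_\Kb,\Q_{\ell_0})$ satisfies Deligne's conjecture for one prime $\ell_0\ne p$.
\begin{enumerate}
\item[(i)] Conjecture \ref{conj} holds for $(X,w)$ for every $w$.
\item[(ii)] For almost all $\ell$, the coinvariants $H^3(X_\Kb,\Z_\ell)_{I_K}$ are torsion-free.
\item[(iii)] The group $\mathrm{CH}^2(X_\Kb)^{\mathrm{Gal}(\Kb/K)}$ has finite prime-to-$p$ torsion.
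\end{enumerate}
\end{cor}

\begin{proof}
Deligne's conjecture is known in the degrees $w\ne3$. So Theorem \ref{B} (1) gives (i), and also $\WM_\ell(X)$ for all $\ell\ne p$. Then (ii) and (iii) follow from \cite[Proposition 3.9 and Corollary 10.8]{KI}.
\end{proof}

For example, the conclusions hold unconditionally for the semi-stable threefolds of T.~Ito \cite{TI}, which were left aside in \cite[Remark 3.3]{KI}. They also hold for the three-dimensional complete intersections in abelian varieties covered by Wear's theorem \cite{We}.

\end{document}
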